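\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=black,linkcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\AVR}{\mathrm{AVR}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bN}{\overline{\mathbb{N}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

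\title[Torsion and the Pan--Rong Conjecture]{Torsion in Fundamental Groups and the Pan--Rong Conjecture in Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an open manifold with non-negative Ricci curvature whose universal cover has asymptotic volume ratio at least $v>0$. We show that the finite subgroups of $\pi_1(M)$ have order at most $C(v)$ if $\dim M\le5$, or if $\dim M=6$ and $\pi_1(M)$ is infinite. Both ranges are sharp. This settles the torsion case of the Pan--Rong conjecture in dimension six. We prove further that the conjecture holds in dimension six unless $\pi_1(M)$ is virtually a subgroup of $\Q$, and that for each $v$ only finitely many fundamental groups occur in dimensions at most five. The main tool is a form of Poincar\'e duality in codimension one for non-collapsed Ricci limit spaces.
\end{abstract}

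\maketitle

\section{Introduction}

The asymptotic volume ratio of an open $n$-manifold $M$ with $\Ric\ge0$ is
$$\AVR(M)=\lim_{r\to\infty}\frac{\vol(B_r(p))}{\omega_nr^n},$$
and one speaks of Euclidean volume growth when it is positive. In that case Li and Anderson (\cite{Li86,And90}) showed that $|\pi_1(M)|\le\AVR(M)^{-1}$. With no volume assumption, Milnor's conjecture that $\pi_1(M)$ is finitely generated fails in every dimension $n\ge4$, by the examples of Bru\`e-Naber-Semola (\cite{BNS25,BNS23}) and Wu-Yan (\cite{WY26}). The fundamental groups of these examples are infinite subgroups of $\Q/\Z$.

Pan and Rong (\cite{PR18}) conjectured that $\pi_1(M)$ is finitely generated as soon as the universal cover $\tilde M$ has Euclidean volume growth. The strongest results so far are due to Huang-Huang in dimension four and to Huang in dimensions five and six.

\begin{theorem}[\cite{HH25,Hua26}]\label{Known}
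Let $M$ be an open $n$-manifold with $\Ric\ge0$ and $\AVR(\tilde M)\ge v>0$.
\begin{itemize}
\item[(1)] If $n\le5$, then $\pi_1(M)$ is virtually $\Z^k$ for some $k\le4$.
\item[(2)] If $n=6$, then $\pi_1(M)$ has an abelian subgroup of index at most $C(v)$.
\end{itemize}
\end{theorem}

Finite generation in dimension six is left open in \cite{Hua26}, and part (1) does not bound the size of the torsion. In both papers, torsion is handled by \cite[Lemma 3.2]{HH25}, which forbids a finite group to act freely with a small orbit near a cone splitting $\R^{n-3}$. That lemma rests on the fact, from \cite{BPS24}, that certain two-dimensional slices are spheres. Such control is lost when fewer Euclidean directions are present: a four-dimensional cross-section need not be a manifold, and its topological type is not stable.

In this paper we work with the cohomology of the cross-section instead of its topological type. Our main result is the following.

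\begin{theorem}\label{Main}
For each $v>0$ there is $C(v)$ with the following property. Let $M$ be an open $n$-manifold with $\Ric\ge0$ and $\AVR(\tilde M)\ge v$. Assume that $n\le5$, or that $n=6$ and $\pi_1(M)$ is infinite. Then every finite subgroup of $\pi_1(M)$ has order at most $C(v)$.
\end{theorem}

In particular, in dimension six $\pi_1(M)$ contains no infinite subgroup of $\Q/\Z$. So the groups of \cite{BNS25,BNS23,WY26} cannot occur there with a cover of Euclidean volume growth. For subgroups of large rank we prove finite generation in all dimensions. The case $n=5$ of the next theorem is contained in \cite{Hua26}.

\begin{theorem}\label{Rank}
Let $M$ be an open $n$-manifold, $n\ge4$, with $\Ric\ge0$ and $\AVR(\tilde M)>0$. Every abelian subgroup of $\pi_1(M)$ that contains $\Z^{n-4}$ is finitely generated.
\end{theorem}

Together with Theorem \ref{Known}, these theorems have the following consequences.

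\begin{corollary}\label{Cor}
Fix $v>0$, and consider open $n$-manifolds $M$ with $\Ric\ge0$ and $\AVR(\tilde M)\ge v$.
\begin{itemize}
\item[(1)] If $n=6$, then $\pi_1(M)$ is finite, or it has a subgroup of index at most $C(v)$ which is free abelian of finite rank or is a subgroup of $\Q$.
\item[(2)] If $n\le5$, then $\pi_1(M)$ belongs to a finite list of groups depending only on $v$.
\end{itemize}
\end{corollary}

Behind Theorem \ref{Main} is a local statement in all dimensions. It says that large free actions can concentrate only in codimension six.

\begin{theorem}\label{Local}
Let $(N_i,p_i)\to(X,x)$ be a Gromov-Hausdorff convergent sequence of complete oriented $n$-manifolds, $n\ge5$, with $\Ric\ge-(n-1)$ and $\vol(B_1(p_i))\ge v>0$. Let $F_i$ be finite groups acting freely and isometrically on $N_i$, with $\diam(F_ip_i)\to0$. If some tangent cone at $x$ splits $\R^{n-5}$, then $|F_i|$ is bounded.
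\end{theorem}

The hypothesis on $x$ holds outside a subset of $X$ of Hausdorff dimension at most $n-6$ (\cite{CC97}). The same method gives a Synge type theorem in dimension four.

\begin{theorem}\label{Closed}
Let $M$ be a closed $4$-manifold with finite fundamental group, $\Ric\ge-3$ and $\diam(M)\le D$. If $\vol(B_1(\tilde p))\ge v>0$ for some $\tilde p\in\tilde M$, then $|\pi_1(M)|\le C(D,v)$. In particular $\vol(M)\ge v/C(D,v)$.
\end{theorem}

\begin{remark}\quad
\begin{itemize}
\item[(1)] The dimensions are sharp. The Stenzel metric on $T^*S^3$ (\cite{Ste93}) is Ricci flat, has Euclidean volume growth, and carries a free isometric $SU(2)$-action. Hence $T^*S^3/\Z_m$ and $S^1\times T^*S^3/\Z_m$ violate the bound of Theorem \ref{Main} in dimensions six and seven. Blowing down $\R^{n-6}\times T^*S^3$ shows that $\R^{n-5}$ cannot be replaced by $\R^{n-6}$ in Theorem \ref{Local}. Lens spaces and their products with spheres show that Theorem \ref{Closed} fails for $n=3$ and $n\ge5$.
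\item[(2)] We do not prove the whole Pan--Rong conjecture in dimension six. The case not decided here is that of a group which is virtually a non-cyclic subgroup of $\Q$.
\item[(3)] Theorems \ref{Main}, \ref{Rank}, \ref{Local} and \ref{Closed} do not depend on Theorem \ref{Known}.
\end{itemize}
\end{remark}

The proof of Theorem \ref{Local} is a parity argument in Borel's equivariant cohomology. If a four-dimensional cross-section has no rational cohomology in odd degrees, then a multiple $D$ of the fundamental class of the cone is equivariant. The order of a group acting freely nearby must then divide $D$, up to a bounded factor.

The difficulty is the vanishing in degree three, since Ricci limit spaces do not satisfy Poincar\'e duality in general. We prove the duality we need in Theorem \ref{Duality}. Related statements were obtained for Alexandrov spaces by Mitsuishi (\cite{Mit16}), and for analytic cohomology in special cases such as Einstein limits by Honda (\cite{Hon17}). Toponogov comparison and Perelman's stability theorem are not available here. We use harmonic almost splitting maps as charts on the regular set, where the transformation theorem (\cite{CJN21}) makes them non-degenerate, and we reach the singular set by an induction on the volume density.

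Section 2 collects facts on limit spaces and their charts. Section 3 proves the duality theorem. Section 4 bounds free actions and proves Theorems \ref{Local}, \ref{Main} and \ref{Closed}. Section 5 proves Theorem \ref{Rank} and Corollary \ref{Cor}. Three auxiliary lemmas are proved in the appendix.

\section{Preliminary}

Manifolds are connected unless they are open subsets of a given space. Cohomology means sheaf (\v Cech) cohomology, and $H_c^*$ has compact supports. Coefficients are rational unless they are specified. We use \cite{Bre97} for its standard properties.

\subsection{Non-collapsed Ricci Limit Spaces}

Fix $n\ge2$. For $\kappa\ge0$, let $\cM(\kappa)$ be the class of pointed limits of complete \emph{oriented} $n$-manifolds with $\Ric\ge-(n-1)\kappa_i$, $\kappa_i\to\kappa$, and $\inf_i\vol(B_1(p_i))>0$. We call its members \emph{limit spaces}. Rescalings and non-collapsed limits of limit spaces are again limit spaces.

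For $X\in\cM(\kappa)$, let $\theta(x,r)$ be the ratio of $\mathcal H^n(B_r(x))$ to the volume of an $r$-ball in the space form of curvature $-\kappa$. Put $\Theta(x)=\lim_{r\to0}\theta(x,r)$, and for $\kappa=0$ put $\AVR(X)=\lim_{r\to\infty}\theta(x,r)$. We recall the following facts from \cite{CC96,CC97,CC00}.

\begin{itemize}
\item[(F1)] The ratio $\theta\le1$ is non-increasing in $r$ and continuous under non-collapsed convergence. So $\Theta$ is positive and lower semicontinuous. If $\kappa=0$ and $\Theta(x)=\AVR(X)$, then $X$ is a metric cone with vertex $x$. Tangent cones are metric cones, and so are asymptotic cones when $\AVR>0$.
\item[(F2)] A metric cone $Y\in\cM(0)$ has the form $\R^k\times C(Z_0)$ with $\diam Z_0<\pi$. Its vertices form $\R^k\times\{o\}$, and $\Isom(Y)=\Isom(\R^k)\times\Isom(Z_0)$. If $k\ge n-2$, then $Y$ is homeomorphic to $\R^n$. If $Y=\R^j\times C(Z)$ and $m=n-j-1\ge2$, then $Z$ is a non-collapsed $\mathrm{RCD}(m-1,m)$ space (\cite{Ket15,DG18}).
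\item[(F3)] For $t<1$, the closed set $\{\Theta\le t\}$ has Hausdorff dimension at most $n-2$. Its complement meets each connected open set in a dense path-connected subset (\cite[Theorem 3.9]{CC00}).
\item[(F4)] $\Isom(X)$ is a Lie group.
\end{itemize}

\begin{lemma}\label{H1}
We have $H^1(Z)=0$ for every $\mathrm{RCD}(m-1,m)$ space $Z$ with $m\ge2$. We have $H^1(Y)=0$ for every $Y\in\cM(0)$ with $\AVR(Y)>0$.
\end{lemma}

\begin{proof}
A non-zero class gives a connected regular covering whose deck group is a non-zero subgroup of $\Q$, hence is infinite. The covering satisfies the same RCD condition (\cite{MW19}). For $Z$ this contradicts the Bonnet-Myers theorem. For $Y$ we use the argument of \cite{And90}. If $k$ deck transformations move a lift $\hat y$ of $y$ by at most $s$, then $\mathcal H^n(B_{r+s}(\hat y))\ge k\mathcal H^n(B_r(y))$. Bishop's inequality (\cite{DG18}) gives $k\le\AVR(Y)^{-1}$.
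\end{proof}

\subsection{Almost Splitting Maps as Charts}

The following is the canonical Reifenberg theorem.

\begin{theorem}[{\cite[Theorem 7.10]{CJN21}}]\label{Chart}
There are $\epsilon_0,c\in(0,\frac1{10})$, depending only on $n$, as follows. If $X\in\cM(\kappa)$, $\kappa r^2\le\epsilon_0$ and $\theta(x,r)\ge1-4\epsilon_0$, then there is $u:\overline B_{cr}(x)\to\R^n$ with $u(x)=0$, whose image contains $B_{c^2r}(0)$, such that
$$r^{-1}d(a,b)^2\le|u(a)-u(b)|\le2d(a,b).$$
\end{theorem}

On a manifold, $u$ is a harmonic almost splitting map, and the assertion about the image follows from invariance of domain. Both assertions pass to limit spaces by the Arzel\`a-Ascoli theorem. Thus
$$\cR=\cR(X):=\{\Theta>1-3\epsilon_0\}$$
is an open subset of $X$ and a topological $n$-manifold.

Let $X_i\to X=X_\infty$ be a non-collapsed convergent sequence of limit spaces. Realize the convergence inside a proper metric space $\Xi$. With $\bN=\mathbb N\cup\{\infty\}$, put
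$$\cX=\{(z,i):z\in X_i\}\subset\Xi\times\bN.$$
This space is locally compact, and its \emph{fibers} are the $X_i$. The continuity of \v Cech cohomology gives the following.

\begin{itemize}
\item[(C)] Let $\mathcal U\subset\cX$ be open. If a class in $H_c^q(\mathcal U)$ vanishes on $\mathcal U\cap X$, then it vanishes on $\mathcal U\cap X_i$ for all large $i$. The same holds over $\Z$.
\end{itemize}

The charts can be glued into product neighborhoods in $\cX$. This is the gluing step of Perelman's stability theorem (cf.\ \cite[\S6]{Sie72}), and we recall the proof in the appendix.

\begin{lemma}\label{Product}
Let $K\subset\cR(X)$ be compact. After passing to a subsequence, there are an open neighborhood $V$ of $K$ and a fiber preserving open embedding $e:V\times\bN\to\cX$ with $e(z,\infty)=z$.
\end{lemma}

The next lemma is a cohomological form of the stability of orientations (\cite{Hon17,BBP24}).

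\begin{lemma}\label{Top}
Let $X$ be a limit space and $U\subset X$ a non-empty connected open set.
\begin{itemize}
\item[(1)] $\cR(X)$ is orientable, $H_c^q(U)=0$ for $q>n$, and $H_c^n(U;\Z)\to H_c^n(X;\Z)$ is an isomorphism of infinite cyclic groups.
\item[(2)] The map $H_c^{n-1}(U\cap\cR)\to H_c^{n-1}(U)$ is onto.
\item[(3)] If $X_i\to X$, then after passing to a subsequence some $\tau\in H^n_c(\cX;\Z)$ restricts to a generator on every fiber.
\item[(4)] A limit of orientation preserving isometries of the $X_i$ preserves orientation, that is, acts trivially on $H_c^n(X;\Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{Product} to oriented manifolds converging to $X$. It shows that each compact subset of $\cR$ has an orientable neighborhood, so $\cR$ is orientable. By (F3), $U\cap\cR$ is connected and $H_c^q(U\setminus\cR;\Z)=0$ for $q\ge n-1$. The long exact sequence gives (1) and (2).

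For (3), take a coordinate ball $V$ in Lemma \ref{Product}. Pull a generator of $H_c^n(V;\Z)$ back to $V\times\bN$ and extend it by zero. For (4), the isometries and their limit define a homeomorphism $g$ of $\cX$. If $g^*\tau+\tau$ vanished on $X$, then by (C) it would vanish on $X_i$ for large $i$, which is false.
\end{proof}

\section{Duality in Codimension One}

This section proves the following theorem.

\begin{theorem}\label{Duality}
Let $U$ be a connected open subset of a limit space. If $H^1(U)=0$, then $H_c^{n-1}(U)=0$.
\end{theorem}

A loop in $U\cap\cR$ has a \emph{dual class in $U$}. It is the image of the homology class of the loop under
$$H_1(U\cap\cR)\cong H_c^{n-1}(U\cap\cR)\longrightarrow H_c^{n-1}(U).$$
Dual classes are compatible with inclusions of open sets. By Lemma \ref{Top} (2), they span $H_c^{n-1}(U)$.

\begin{definition}
A point $x$ is \emph{good} if every open neighborhood $U$ of $x$ contains a neighborhood $V$ such that all loops in $V\cap\cR$ have zero dual class in $U$.
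\end{definition}

\begin{lemma}\label{Global}
Theorem \ref{Duality} holds for $U$ if all points of $U$ are good.
\end{lemma}

\begin{proof}
A linear functional on $H_c^{n-1}(U)$ defines a class $\varphi\in H^1(U\cap\cR)$, and it suffices to show that $\varphi=0$. Let $j:U\cap\cR\to U$ be the inclusion. By (F3), $j_*\Q=\Q$. Hence the Leray sequence
$$0\to H^1(U)\to H^1(U\cap\cR)\to H^0(U;R^1j_*\Q)$$
is exact. As all points are good, $\varphi$ maps to zero on the right. So $\varphi$ comes from $H^1(U)=0$.
\end{proof}

For $w\in(0,1]$, consider the statement
\begin{equation}\tag{$P_w$}
H_c^{n-1}(Y)=0\ \text{ for every }Y\in\cM(0)\text{ with }\AVR(Y)\ge w.
\end{equation}

\begin{lemma}\label{Open}
If $(P_w)$ holds, then there is $\delta\in(0,w)$ such that, in every limit space, every point with $\Theta>w-\delta$ is good.
\end{lemma}

\begin{proof}
For $k=1,2$, call $z$ \emph{$(k,t)$-regular} if $\theta(z,t)\ge1-k\epsilon_0$. Such a point lies in $\cR$, and it remains $(k,t')$-regular for $t'\le t$. Call a pair $(z,s)$ in $X\in\cM(\kappa)$ \emph{$\delta$-admissible} if $\kappa(s/\delta)^2\le\delta$ and $\theta(z,s/\delta)\ge w-\delta$.

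\begin{sublemma}\label{Uniform}
There are $\eta,\eta',\delta>0$ and $C\ge8$ such that the following hold for every $\delta$-admissible pair $(z,s)$.
\begin{itemize}
\item[(a)] $B_s(z)$ contains a $(1,\eta s)$-regular point.
\item[(b)] Any two $(1,\eta s)$-regular points of $B_{3s}(z)$ are joined in $B_{4s}(z)$ by a path of $(2,\eta's)$-regular points.
\item[(c)] Every loop of $(2,\eta's)$-regular points in $B_{8s}(z)$ has zero dual class in $B_{Cs}(z)$.
\end{itemize}
\end{sublemma}

\begin{proof}
We choose $\eta$, $\eta'$ and $C$ in this order, and decrease $\delta$ each time. In each step, suppose there are counterexamples $(X_i,z_i)$, scaled so that $s=1$, with $\delta_i\to0$. They subconverge to some $(Y,y)\in\cM(0)$ with $\AVR(Y)\ge w$.

(a) Here $\eta_i\to0$. Some $a\in B_1(y)$ has $\theta(a,t)>1-\epsilon_0$ for some $t>0$. Points of $X_i$ converging to $a$ are eventually $(1,\eta_i)$-regular, a contradiction.

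(b) Here $\eta_i'\to0$. The two points converge to points with $\Theta\ge1-\epsilon_0$. By (F3), these are joined by a path in $B_4(y)\cap\{\Theta>1-\frac32\epsilon_0\}$. By compactness, $\theta(\cdot,t)>1-\frac32\epsilon_0$ along the path for a single $t>0$. Broken geodesics in $X_i$ approximating the path consist of $(2,t)$-regular points for large $i$, a contradiction.

(c) Here $C_i\to\infty$. Let $\gamma_i$ be the offending loops. They accumulate only on the compact set $K\subset\cR(Y)$ of $(2,\eta')$-regular points of $\overline B_8(y)$. Choose open sets $K\subset V\Subset V'$, with $V'$ relatively compact in the domain of an embedding $e$ from Lemma \ref{Product}. Then $\gamma_i\subset e(V\times\{i\})$ for large $i$.

Since $V'$ is a manifold, the image of $H_c^{n-1}(V)\to H_c^{n-1}(V')$ has a finite basis $\beta_1,\dots,\beta_l$. By $(P_w)$, these classes vanish in $Y$, hence in $B_R(y)$ for some large $R$. Pull them back to $V'\times\bN$, and extend them by zero to $\mathcal U=\{(z,i):d(z,z_i)<R\}$, where $z_\infty=y$. By (C), they vanish on $B_R(z_i)$ for large $i$. The dual class of $\gamma_i$ in $B_R(z_i)$ is a combination of these restrictions, so it is zero. This is a contradiction once $C_i>R$.
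\end{proof}

Let $\Theta(x)>w-\delta$. By (F1), there is $r_0>0$ such that $(z,s)$ is $\delta$-admissible for all $z\in B_{r_0}(x)$ and $s\le r_0$. Let $r\le r_0$ and let $\gamma$ be a loop in $B_r(x)\cap\cR$. We show that $\gamma$ has zero dual class in $B_{(C+1)r}(x)$, which proves the lemma.

Put $s_k=2^{-k}r$ and fix a large integer $m$. Divide $\gamma$ into arcs of diameter at most $s_m$ by cyclically ordered points $z_l$. For $0\le k\le m$, use (a) to choose a $(1,\eta s_k)$-regular point $a_{l,k}\in B_{s_k}(z_l)$. Then use (b) to build a grid:
\begin{itemize}
\item join $a_{l,k}$ to $a_{l+1,k}$, applying (b) to $(z_l,s_k)$;
\item for $k<m$, join $a_{l,k}$ to $a_{l,k+1}$, applying (b) to $(z_l,s_{k+1})$.
\end{itemize}
For each $k$, the paths of the first kind form a loop $\gamma_k$.

The quadrilateral with corners $a_{l,k},a_{l+1,k},a_{l+1,k+1},a_{l,k+1}$ lies in $B_{8s_{k+1}}(z_l)$ and consists of $(2,\eta's_{k+1})$-regular points. By (c), it has zero dual class in $B_{(C+1)r}(x)$. Summing over $l$ and $k$, we see that $\gamma_m$ and $\gamma_0$ have the same dual class there.

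The loop $\gamma_0$ lies in $B_{5r}(x)$ and consists of $(2,\eta'r)$-regular points, so its dual class vanishes by (c). The loop $\gamma_m$ is uniformly $5s_m$-close to $\gamma$. For large $m$ it is therefore homotopic to $\gamma$ in the manifold $B_r(x)\cap\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Duality}]
By Lemmas \ref{Global} and \ref{Open}, it suffices to prove $(P_w)$ for all $w>0$. The statement $(P_1)$ holds, since then $Y=\R^n$. Let $w_0$ be the infimum of the $w$ for which $(P_w)$ holds, and suppose $w_0>0$.

We first prove $(P_{w_0})$. Let $\AVR(Y)=w_0$. By Lemma \ref{Open}, every point with $\Theta>w_0$ is good. If all points of $Y$ are of this kind, then $H_c^{n-1}(Y)=0$ by Lemmas \ref{H1} and \ref{Global}.

Otherwise $Y=\R^k\times C(Z_0)$ as in (F2), and the points with $\Theta=w_0$ are vertices. If $k\ge n-2$, then $Y$ is homeomorphic to $\R^n$ and we are done. If $k\le n-3$, put $U=Y\setminus(\R^k\times\{o\})$. All points of $U$ are good, and $H^1(U)=H^1(Z_0)=0$ by Lemma \ref{H1}. Hence $H_c^{n-1}(U)=0$. The exact sequence
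$$H_c^{n-1}(U)\to H_c^{n-1}(Y)\to H_c^{n-1}(\R^k)=0$$
gives $H_c^{n-1}(Y)=0$.

Now let $\delta$ be given by Lemma \ref{Open} for $w_0$. If $\AVR(Y)\ge w_0-\frac\delta2$, then all points of $Y$ are good, so $H_c^{n-1}(Y)=0$ by Lemmas \ref{H1} and \ref{Global}. This contradicts the choice of $w_0$.
\end{proof}

\section{Bounding Free Actions}

\begin{proposition}\label{Parity}
Let $(N_i,p_i,F_i)\to(X,x,G)$ be an equivariantly convergent, non-collapsed sequence of complete oriented $n$-manifolds with a uniform lower Ricci bound. Assume that the $F_i$ are finite and act freely, and that $\diam(F_ip_i)$ is bounded. Suppose there is a non-empty, bounded, connected, $G$-invariant open set $U\subset X$ with
\begin{equation}\label{Odd}
H_c^q(U)=0\quad\text{whenever }n-q\text{ is odd}.
\end{equation}
Then $|F_i|$ is bounded.
\end{proposition}

\begin{proof}
Suppose that $|F_i|\to\infty$ along a subsequence. We pass to further subsequences freely.

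\textbf{Step 1: homomorphisms.} The group $G$ is a compact Lie group. The approximating maps $F_i\to G$ are almost multiplicative, so they are uniformly close to homomorphisms $\phi_i:F_i\to G$ (\cite[Theorem 4.3]{GKR74}; see also \cite[Lemma 3.2]{MRW08}). Thus
\begin{equation}\label{Equiv}
\max_{a\in F_i}d(az_i,\phi_i(a)z)\to0\quad\text{whenever }N_i\ni z_i\to z\in X.
\end{equation}
Let $\Lambda$ be the identity component of $G$, and put $A_i=\phi_i^{-1}(\Lambda)$. The index of $A_i$ is at most $|G/\Lambda|$, so $|A_i|\to\infty$.

\textbf{Step 2: an equivariant fundamental class.} Let $E$ be a closed $(n+2)$-connected manifold with a free $\Lambda$-action, for instance a Stiefel manifold. Then $B=E/\Lambda$ is simply connected, and $H^r(B)=H^r(B\Lambda)=0$ for odd $r\le n+1$. The bundle $E\times_\Lambda U\to B$ has a spectral sequence
$$E_2^{r,q}=H^r(B)\otimes H_c^q(U)\Longrightarrow H_c^{r+q}(E\times_\Lambda U).$$
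The differential $d_r$ sends $E_r^{0,n}$ to $E_r^{r,n-r+1}$. This group vanishes for odd $r$ by the choice of $B$, and for even $r$ by \eqref{Odd}. So restriction to a fiber maps $H_c^n(E\times_\Lambda U)$ onto $H_c^n(U)$. Clearing denominators, we get an integer $D>0$ and a class
$$\alpha\in H_c^n(E\times_\Lambda U;\Z)$$
whose restriction to a fiber is $D$ times a generator.

\textbf{Step 3: transfer to $N_i$.} The group $G$ acts linearly and isometrically on the Banach space $C^0(\overline U)$. Put $h(w)=\min\{1,d(w,X\setminus U)\}$, with $h=1$ if $U=X$. Define $\iota:\Xi\to C^0(\overline U)$ by
$$\iota(z)(w)=\max\{0,h(w)-d(z,w)\}.$$
This map is $1$-Lipschitz and compactly supported. On $X$ it is equivariant, vanishes exactly outside $U$, and is injective on $U$. So it identifies the one-point compactification $U^+$ with $\iota(X)\cup\{0\}$.

Regard $\alpha$ as a class on the pair $(E\times_\Lambda U^+,E\times_\Lambda\{0\})$. By tautness, it extends to $(E\times_\Lambda\cN,E\times_\Lambda\{0\})$, where $\cN$ is a small metric neighborhood of $U^+$. Let $\alpha'\in H^n(\cN,0;\Z)$ be the restriction of the extension to a fiber.

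After discarding finitely many $i$, the map $\iota$ sends $\cX$ into $\cN$. The class $\iota^*\alpha'\in H_c^n(\cX;\Z)$ restricts on $X$ to $D$ times a generator. By Lemma \ref{Top} (3) and (C), the same is true on $N_i$ for large $i$.

Define $f_i:N_i\to C^0(\overline U)$ by
$$f_i(z)=\frac1{|A_i|}\sum_{a\in A_i}\phi_i(a)^{-1}\iota(az).$$
Then $f_i(az)=\phi_i(a)f_i(z)$ for $a\in A_i$, and the supports of the $f_i$ are uniformly bounded. By \eqref{Equiv}, $\sup_{N_i}\|f_i-\iota\|\to0$. For large $i$, the linear homotopy from $f_i$ to $\iota|_{N_i}$ stays in $\cN$ and has compact support. Hence $f_i^*\alpha'$ is $D$ times a generator of $H_c^n(N_i;\Z)$.

\textbf{Step 4: divisibility.} Let $A_i$ act on $E$ through $\phi_i$. Pulling $\alpha$ back by $\mathrm{id}\times f_i$, we get a class in $H_c^n(E\times_{A_i}N_i;\Z)$ that restricts to $f_i^*\alpha'$ on $N_i$. Since $A_i$ acts freely on $N_i$, the projection $E\times_{A_i}N_i\to N_i/A_i$ is a fiber bundle with fiber $E$. It therefore induces an isomorphism on $H_c^n(\cdot\,;\Z)$. Thus $f_i^*\alpha'$ is pulled back by the covering $N_i\to N_i/A_i$.

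If $N_i/A_i$ were non-orientable, its top cohomology would be $\Z_2$ and we would have $D=0$. So it is orientable, and $|A_i|$ divides $D$. This contradicts $|A_i|\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{Local}}

Suppose $|F_i|\to\infty$ along a subsequence. Choose $\lambda_i\to\infty$ so slowly that $\lambda_i\diam(F_ip_i)\to0$ and, along a further subsequence,
$$(\lambda_iN_i,p_i,F_i)\to(Y,y,G),\qquad Y=\R^{n-5}\times C(Z).$$
Here $Y$ is the given tangent cone and $Z$ is an $\mathrm{RCD}(3,4)$ space. The group $G$ fixes the vertex $y$, so $U=B_1(y)$ is invariant. Since $U$ is homeomorphic to $Y$,
$$H_c^q(U)\cong\tilde H^{q-n+4}(Z).$$
This vanishes for $q\le n-5$. It vanishes for $q=n-3$ by Lemma \ref{H1}, and for $q>n$ by Lemma \ref{Top}. As $U$ is contractible, Theorem \ref{Duality} shows that it vanishes for $q=n-1$. So \eqref{Odd} holds, and Proposition \ref{Parity} gives a contradiction. \qed

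\subsection{Proof of Theorem \ref{Main}}

Multiplying by a Euclidean space, we may assume $n\in\{5,6\}$. We claim that $\tilde M$ has an asymptotic cone splitting $\R^{n-5}$. For $n=5$ there is nothing to prove. For $n=6$ the group $\pi_1(M)$ is infinite, so it has elements $\gamma_j$ with $r_j=d(\gamma_j\tilde p,\tilde p)\to\infty$. A limit of $(r_j^{-1}\tilde M,\tilde p)$ is a metric cone with an isometry that moves the vertex. By (F2), it splits a line.

Suppose the theorem fails for manifolds $M_i$ and finite subgroups $F_i\subset\pi_1(M_i)$ with $|F_i|\to\infty$. Scale $\tilde M_i$ down until it is $i^{-1}$-close to such an asymptotic cone and $\diam(F_i\tilde p_i)\le i^{-1}$. The unit balls have volume at least $v\omega_n$. A subsequence converges to a metric cone splitting $\R^{n-5}$, which is its own tangent cone at the vertex. This contradicts Theorem \ref{Local}. \qed

\subsection{Proof of Theorem \ref{Closed}}

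Suppose $|\pi_1(M_i)|\to\infty$. The diameter ratio theorem of Kapovitch-Wilking (\cite[Theorem 7]{KW11}) says that, under a lower Ricci bound and an upper diameter bound, compact universal covers have uniformly bounded diameter. So a subsequence of $(\tilde M_i,\pi_1(M_i))$ converges to $(X,G)$, where $X$ is a compact limit space.

Every continuous map $f:X\to S^1$ extends to a neighborhood of $X$ in $\Xi$. Every loop in $X$ is a uniform limit of loops in the simply connected spaces $\tilde M_i$. Hence $f$ has degree zero on all loops and lifts to $\R$. This shows $H^1(X)=0$, and Theorem \ref{Duality} gives $H^3(X)=0$. Proposition \ref{Parity} with $U=X$ yields a contradiction. \qed

\section{Finite Generation}

The proof of Theorem \ref{Rank} follows the general plan of \cite{HH25,Hua26}, which combines \cite{BPS24} with Pan's critical scaling argument (\cite{Pan19}). We organize it as a Morse decomposition in the sense of Conley (\cite{Con78}), indexed by the dimension of a fixed point set.

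Let $\Gamma\subset\pi_1(M)$ be abelian and contain $\Z^{n-4}$. Passing to a subgroup of index at most two, we assume that it preserves the orientation of $\tilde M$. Let $\Omega$ be the set of equivariant asymptotic cones of $(\tilde M,\tilde p,\Gamma)$. It is compact, connected and invariant under scaling. We use two known facts.

\begin{itemize}
\item[(G1)] If $Gy$ is connected for all $(Y,y,G)\in\Omega$, then $\Gamma$ is finitely generated (\cite[Lemma 2.5]{Pan20}).
\item[(G2)] Each such $G$ contains a closed subgroup $\R^{n-4}$ (\cite[Corollary 3.2]{PY24}).
\end{itemize}

Let $(Y,y,G)\in\Omega$, and write $Y=\R^k\times C(Z_0)$ as in (F2), with $y=(0,o)$. Each $g\in G$ has the form $(a,z)\mapsto(A_ga+v_g,h_gz)$. Let $\rho(g)$ be the same map with $v_g$ replaced by $0$. Put
$$K=G_y,\qquad L=\overline{\rho(G)}.$$
Then $K\subset L$ are compact abelian groups. They preserve orientation by Lemma \ref{Top} (4). Since $G$ is abelian, $K$ fixes $Gy$ pointwise. The following elementary lemma (cf.\ \cite[Lemma 4.3]{HH25}) is proved in the appendix.

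\begin{lemma}\label{Scaling}
There are linear subspaces $W_0,W\subset\R^k$, acting by translations, with the following properties.
\begin{itemize}
\item[(1)] $(\lambda Y,y,G)$ tends to $(Y,y,W_0\times K)$ as $\lambda\to\infty$, and to $(Y,y,W\times L)$ as $\lambda\to0$.
\item[(2)] $L$ fixes $W$ pointwise, and $\dim W\ge n-4$.
\item[(3)] If $L$ fixes $Gy$ pointwise, then $Gy$ is a closed subgroup of $\R^k$ with identity component $W_0$ and linear span $W$.
\end{itemize}
\end{lemma}

In particular, every asymptotic cone of $\tilde M$ has the form $\R^{n-4}\times C(Z)$. For these spaces $Z$ we have the following.

\begin{theorem}[{\cite[Theorems 1.4, 1.6, 1.10, 1.11]{BPS24}}]\label{BPS}
Each $Z$ is a closed topological $3$-manifold. It is homeomorphic to $S^3$ if the cone splits $\R^{n-3}$. If $Z_j\to Z$, then $Z_j$ is homeomorphic to $Z$ for large $j$. There are $b\ge1$ and $r_0>0$, depending only on $\AVR(\tilde M)$, such that each ball $B_r(z)\subset Z$ with $r\le r_0$ is contractible in $B_{br}(z)$.
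\end{theorem}

Since $\Omega$ is connected, all the spaces $Z$ are homeomorphic. Suppose they are not spheres. Then $k=n-4$ for every cone. By (G2) and invariance of domain, $Gy=\R^{n-4}$, and (G1) finishes the proof. \emph{From now on we assume that every $Z$ is homeomorphic to $S^3$.}

\subsection{Stability of Fixed Point Sets}

Call $(Y,y,H)$ a \emph{rotation triple} if $Y=\R^{n-4}\times C(Z)$ is an asymptotic cone of $\tilde M$, and $H$ is a compact abelian group of orientation preserving isometries fixing $\R^{n-4}\times\{o\}$ pointwise. Limits of rotation triples are rotation triples. The groups $K$ and $L$ above give rotation triples for one and the same splitting.

The group $H$ acts effectively on $Z$. If it is non-trivial, it has a subgroup $P$ of prime order. By Smith's theorem (\cite{Smi39}), $\Fix_Z(P)$ is empty or a circle. A compact group acting on a circle fixes all of it, two points, or no point. So $\Fix_Z(H)$ is always one of $S^3,S^1,S^0,\emptyset$. Put
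$$\mu(H)=\dim\Fix_Y(H).$$
Then $\mu(H)$ determines which case occurs. In particular, $\mu(K)\ge\mu(L)$, and equality implies $\Fix_Y(K)=\Fix_Y(L)$.

We need a local form of Smith theory. It is classical in substance (cf.\ \cite{Bre72}), and we prove it in the appendix.

\begin{lemma}\label{Smith}
Let $P=\Z_p$, $p$ prime, act on $S^3$. Let $\emptyset\ne U_0\subset\dots\subset U_4$ be compact invariant sets such that each inclusion is null-homotopic. Then $U_4^P\ne\emptyset$, and $\tilde H^*(U_4^P;\Z_p)\to\tilde H^*(U_0^P;\Z_p)$ is zero.
\end{lemma}

\begin{lemma}\label{Stable}
If rotation triples $(Y_j,y_j,H_j)$ converge to $(Y,y,H)$, then $\mu(H_j)=\mu(H)$ for large $j$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we have $(Z_j,H_j)\to(Z,H)$. All fixed sets below are taken in $Z_j$ or $Z$. By \cite[Theorem 0.8]{PR18}, a non-trivial group of isometries of $Y_j$ moves some point of $B_1(y_j)$ by a definite amount. So if $H$ is trivial, then $H_j$ is trivial for large $j$. Assume that $H$, and hence $H_j$, is non-trivial. The sets $\Fix(H_j)$ accumulate only on $\Fix(H)$, which settles the case $\Fix(H)=\emptyset$.

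Let $z\in\Fix(H)$ and $z_j\to z$. Then $\diam(H_jz_j)\to0$. Let $U_j(t)$ be the closed $t$-neighborhood of $H_jz_j$. Choose $P_j\subset H_j$ of prime order $p_j$, and put $C_j=\Fix(P_j)$.

For fixed small $t$ and large $j$, Theorem \ref{BPS} shows that $U_j(t)$ is contractible in $U_j(2bt)$. Put $a=(2b)^4$. By Lemma \ref{Smith}, $C_j\cap U_j(at)\ne\emptyset$, and the map
\begin{equation}\label{Zero}
\tilde H^*(C_j\cap U_j(at);\Z_{p_j})\to\tilde H^*(C_j\cap U_j(t);\Z_{p_j})
\end{equation}
is zero. Thus $C_j$ is a circle. Fix a small $t_0$. By \eqref{Zero} in degree one, $C_j\not\subset U_j(t_0)$ for large $j$. Since $C_j$ has points converging to $z$, it follows that $\diam C_j\ge t_0/2$ for large $j$.

Now let $a^2t<t_0$. By \eqref{Zero} in degree zero, the non-empty invariant set $C_j\cap U_j(at)$ lies in a single component $I$ of $C_j\cap U_j(a^2t)$. So $I$ is $H_j$-invariant, and it is a point or a closed arc. A compact group acts on an arc through a group of order at most two, so $H_j$ has a fixed point in $I$. As $t$ and $z$ are arbitrary, $\Fix(H_j)\to\Fix(H)$ in the Hausdorff sense.

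If the sets $\Fix(H_j)$ are circles, they equal $C_j$. Their limit is then connected and of positive diameter, so it is a circle. If they are pairs of points, their limit is finite and non-empty, so it is $S^0$.
\end{proof}

\subsection{Proof of Theorem \ref{Rank}}

Let $\Omega_{m,l}$ be the set of $(Y,y,G)\in\Omega$ for which $\mu(K)=\mu(L)=m$ and $Gy$ is a linear subspace of dimension $l$. These finitely many sets are disjoint and invariant under scaling.

\emph{Each $\Omega_{m,l}$ is closed.} Let $(Y_j,y_j,G_j)\in\Omega_{m,l}$ converge to $(Y,y,G)$. Then $Gy$ is a linear subspace of dimension $l$. We may assume $K_j\to K'$ and $L_j\to L'$. Clearly $K'\subset K$. If $g_j\to g$, then the translations by $v_{g_j}$ subconverge to an isometry of constant displacement taking $y$ to $gy$, which is the translation by $v_g$. So $\rho(g_j)\to\rho(g)$, and $L\subset L'$. By Lemma \ref{Stable},
$$m=\mu(K')\ge\mu(K)\ge\mu(L)\ge\mu(L')=m.$$

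Order the indices by declaring $(m,l)\prec(m',l')$ if $m>m'$, or if $m=m'$ and $l<l'$. Let $\xi=(Y,y,G)\in\Omega$. By Lemma \ref{Scaling} (1), its blow-up has index $(\mu(K),\dim W_0)$ and its blow-down has index $(\mu(L),\dim W)$. We claim:
\begin{itemize}
\item[($*$)] Either $\xi$ lies in some $\Omega_{m,l}$, or the index of its blow-up is strictly smaller than the index of its blow-down.
\end{itemize}
This is clear if $\mu(K)>\mu(L)$. Otherwise $\Fix_Y(L)=\Fix_Y(K)\supset Gy$, and Lemma \ref{Scaling} (3) applies. Then either $\dim W_0<\dim W$, or $Gy=W$. This proves ($*$).

Let $\Omega^*$ be the non-empty set $\Omega_{m,l}$ of largest index. Suppose $\Omega^*\ne\Omega$. Choose $\delta>0$ so that the closed $\delta$-neighborhood of $\Omega^*$ misses the other sets $\Omega_{m,l}$, and also misses some point of $\Omega$.

Consider the path $\xi(s)=(e^{-s}\tilde M,\tilde p,\Gamma)$, whose accumulation set is $\Omega$. Choose $s_j\to\infty$ with $d(\xi(s_j),\Omega^*)\to0$. Let $t_j>s_j$ be the first time at which $d(\xi(t_j),\Omega^*)=\delta$. Since $\Omega^*$ is compact and invariant, $t_j-s_j\to\infty$.

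Let $\xi$ be a subsequential limit of $\xi(t_j)$. It is at distance $\delta$ from $\Omega^*$, so it lies in no $\Omega_{m,l}$. For each $s\ge0$, its rescaling by $e^s$ is the limit of $\xi(t_j-s)$, and so lies within $\delta$ of $\Omega^*$. Hence the blow-up of $\xi$ belongs to $\Omega^*$. By ($*$), its blow-down has a larger index, which is impossible.

Therefore $\Omega=\Omega^*$. Every orbit $Gy$ is connected, and $\Gamma$ is finitely generated by (G1). \qed

\subsection{Proof of Corollary \ref{Cor}}

(1) Assume $\pi_1(M)$ is infinite. Let $A$ be the abelian subgroup given by Theorem \ref{Known} (2). By Theorem \ref{Main}, its torsion subgroup $T$ has order at most $C(v)$. A finite torsion subgroup is a direct summand, so $A=T\oplus A'$, where $A'$ is torsion-free and has bounded index in $\pi_1(M)$. If $A'$ has rank one, it embeds in $\Q$. Otherwise it contains $\Z^2$, and it is finitely generated by Theorem \ref{Rank}.

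(2) By Theorem \ref{Known} (1), $\pi_1(M)$ has a finite normal subgroup $F$ whose quotient $Q$ is crystallographic of rank at most four (see \cite[Theorem 2.1]{Wil00}). There are finitely many possibilities for $Q$ by Bieberbach's theorem, and for $F$ by Theorem \ref{Main}. Fix a finite presentation of $Q$. An extension of $Q$ by $F$ is determined by the action on $F$ of lifts of the generators, together with the values in $F$ of the relators. So there are finitely many extensions. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{Product}}

Let $x\in K$ and $x_i\to x$. Theorem \ref{Chart} applies at $x_i$ for large $i$, with a fixed radius $r$. The maps $u_i$ subconverge to a chart $u$ at $x$. The maps $e_i=u_i^{-1}\circ u$ are open embeddings of a fixed neighborhood of $x$ into $X_i$. By the lower bound in Theorem \ref{Chart}, they converge uniformly to the identity in $\Xi$.

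Suppose such embeddings $e_i'$ and $e_i''$ are given on neighborhoods $V'$ and $V''$ of compact sets $K'$ and $K''$. On a fixed neighborhood of $K'\cap K''$, the map $(e_i'')^{-1}\circ e_i'$ is defined for large $i$ and tends to the inclusion. By the deformation theorem of Edwards-Kirby (\cite[Theorem 5.1]{EK71}), it agrees on a smaller fixed neighborhood with a homeomorphism $h_i$ of $V''$, where $h_i\to\mathrm{id}$.

So $e_i'$ and $e_i''\circ h_i$ combine to a map on a fixed neighborhood of $K'\cup K''$. This map tends to the identity, and it is an open embedding on each of the two pieces. After a slight shrinking of the domain it is injective for large $i$, because points with the same image are close and so lie in a common piece. Finitely many such steps give embeddings $e_i$ of a neighborhood $V$ of $K$.

Put $e(z,i)=e_i(z)$. If $O\Subset V$ is an open neighborhood of $z$, then $e_i(O)$ is open and its boundary $e_i(\partial O)$ stays away from $z$. Since balls in $X_i$ are connected, $e_i(O)$ contains a ball of fixed radius about $e_i(z)$ for large $i$. Hence $e$ is open. \qed

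\subsection{Proof of Lemma \ref{Scaling}}

Let $V\subset\R^k$ be the common fixed space of the $A_g$, and let $t(g)$ be the $V$-component of $v_g$. Then $t:G\to V$ is a homomorphism. Commutativity gives $(I-A_h)v_g=(I-A_g)v_h$. Choose $g_1,\dots,g_s$ so that $S=\sum_j(I-A_{g_j})^T(I-A_{g_j})$ is invertible on $V^\perp$, and put $q=S^{-1}\sum_j(I-A_{g_j})^Tv_{g_j}$. All these matrices commute, so
\begin{equation}\label{Cocycle}
v_g=t(g)+(I-A_g)q\qquad\text{for all }g\in G.
\end{equation}
Thus $v_g-t(g)$ is bounded, and $t$ is proper. Let $W$ be the span of the closed subgroup $t(G)$. Then (2) follows from (G2). Let $W_0$ be the tangent space at $y$ of the closed submanifold $Gy\cong G/K$.

Rescaling by $\lambda$ replaces $v_g$ by $\lambda v_g$ and leaves $\rho(g)$ unchanged. As $\lambda\to0$, every limit group lies in $W\times L$ by \eqref{Cocycle}. It contains $L$, and it projects onto $W$ because $t(G)$ is cocompact in $W$. So it equals $W\times L$. As $\lambda\to\infty$, the elements with $\lambda v_g$ bounded have the form $\exp(\zeta)g'$, where $g'\in K$ and $\zeta=O(\lambda^{-1})$ lies in a complement of the Lie algebra of $K$. Their limits form $W_0\times K$. This proves (1).

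If $L$ fixes $Gy$ pointwise, then $v_g\in V$ for all $g$. Hence $Gy=t(G)$, which proves (3). \qed

\subsection{Proof of Lemma \ref{Smith}}

We use $\Z_p$ coefficients, with the convention $\tilde H^{-1}(\emptyset)=\Z_p$. For a non-empty compact invariant set $U$, let $\tilde H_P^m(U)$ be the Borel cohomology in degree $m+1$ of the pair formed by the cone over $U$ and $U$. It has a natural spectral sequence with $E_2^{r,q}=H^r(P;\tilde H^q(U))$. Only the rows $0\le q\le3$ can be non-zero.

Each inclusion $U_j\subset U_{j+1}$ induces zero on $E_2$, so it raises the filtration by one. The composite of four of them therefore induces zero on $\tilde H_P^m$. For large $m$, the localization theorem (\cite[Chapter VII, \S1]{Bre72}) gives a natural isomorphism
$$\tilde H_P^m(U)\cong\bigoplus_{q\ge-1}H^{m-q}(BP)\otimes\tilde H^q(U^P).$$
Since $BP$ has non-zero cohomology in every degree, $\tilde H^q(U_4^P)\to\tilde H^q(U_0^P)$ is zero for all $q\ge-1$. The case $q=-1$ says that $U_4^P\ne\emptyset$. \qed

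\end{document}
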